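\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\CC}{\mathbb C}\nc{\Gm}{\mathbb G_m}\nc{\Ga}{\mathbb G_a}
\nc{\bF}{\mathbf F}\nc{\bO}{\mathbf O}
\nc{\cB}{\mathcal B}\nc{\cC}{\mathcal C}\nc{\cH}{\mathcal H}
\nc{\cI}{\mathcal I}\nc{\cK}{\mathcal K}\nc{\cM}{\mathcal M}
\nc{\cN}{\mathcal N}\nc{\cO}{\mathcal O}\nc{\cP}{\mathcal P}
\nc{\cS}{\mathcal S}\nc{\cW}{\mathcal W}
\nc{\fB}{\mathfrak B}\nc{\god}{\mathfrak g_{\bar1}}
\nc{\cg}{\check{\mathfrak g}}\nc{\ct}{\check{\mathfrak t}}
\nc{\tg}{\widetilde{\mathfrak g}}\nc{\cG}{\check G}
\nc{\Fl}{\mathbf{Fl}}\nc{\Gr}{\mathbf{Gr}}
\nc{\gr}{\mathrm{gr}}\nc{\sph}{\mathrm{sph}}\nc{\Sat}{\mathrm{Sat}}
\nc{\pt}{\mathrm{pt}}\nc{\St}{\mathrm{St}}\nc{\IC}{\mathrm{IC}}
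\nc{\GL}{\mathrm{GL}}\nc{\Kir}{\mathrm{Kir}}
\nc{\RcHom}{\mathrm R\mathcal Hom}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\QCoh}{QCoh}\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Sing}{Sing}\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\colim}{colim}

\title{Untwisted Gaiotto equivalence at Iwahori level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the untwisted Gaiotto equivalence of Travkin and Yang from the affine Grassmannian to the affine flag variety. For all $M\le N$, the whole Iwahori Gaiotto category of $\GL(M|N)$ is equivalent to the category of equivariant coherent complexes on the sheared mirabolic Steinberg scheme. This proves a conjecture of Travkin and Yang for $M<N$, and one of Braverman, Finkelberg, Ginzburg and Travkin for $M=N$.
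\end{abstract}
\maketitle

\section{Introduction}

\subsection{Notations}
Put $\bF=\CC(\!(t)\!)$ and $\bO=\CC[\![t]\!]$, and fix $0\le M\le N$ with $N\ge1$. Let $I_N\subset\GL_N(\bO)$ be the upper triangular Iwahori subgroup. A point of $\Gr_N$ is a lattice $L\subset\bF^N$, and a point of $\Fl_N$ is a lattice with a complete flag in $L/tL$. A subset is \emph{bounded} if it lies in a subscheme of finite type. Unless colimits are mentioned, ``generated'' means generated as a thick subcategory.

For $M<N$, let $U\subset\GL_N$ be the unipotent radical of the standard parabolic subgroup of type $(M+1,1,\dots,1)$, and let $\chi(u)=\Res\sum_{i>M}u_{i,i+1}$. The group $\GL_M(\bF)$, placed in the upper left corner, normalizes $(U(\bF),\chi)$. We write $\Av_!$ for the partially defined left adjoint to forgetting $(U(\bF),\chi)$-equivariance. It is defined on holonomic D-modules.

The \emph{Iwahori Gaiotto category} $\cC$ consists of the $(I_M\ltimes U(\bF),\chi)$-equivariant D-modules on $\Fl_N$ that are locally compact, that is, compact as $(U(\bF),\chi)$-equivariant D-modules. For $M=N$ we let $\cC$ be the category of $I_N$-equivariant bounded coherent complexes on $\Fl_N\times\bF^N$. As in \cite{BFGT}, these are supported on the product of a bounded set and a lattice, and are pulled back from a finite-dimensional quotient of the lattice. Replacing $I_M$ and $\Fl_N$ by $\GL_M(\bO)$ and $\Gr_N$ gives the spherical category $\cC^\sph$. Let $r^*\colon\cC^\sph\to\cC$ be the pullback.

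Set $G=\GL_M\times\GL_N$, $K=G(\bO)$ and $I=I_M\times I_N$, and let $W=S_M\times S_N$. A \emph{kernel} is a bounded constructible complex on $J\backslash G(\bF)/J'$, where $J,J'\in\{I,K\}$. Kernels act between $\cC$ and $\cC^\sph$ by convolution. We write this action on the left, using inversion on $\GL_N$. The left and right adjoints of $Q*-$ agree up to a shift and are again given by a kernel, denoted $Q^\vee$.

Let $\cH$ be the category of kernels with $J=J'=I$. It contains the standard and costandard perverse sheaves $\Delta_w,\nabla_w$ for $w$ in the extended affine Weyl group, and the IC sheaves $B_s$ of the simple reflections. We call a coweight $\lambda$ dominant if the $I$-orbit of $t_\lambda$ in $G(\bF)/K$ is open in its $K$-orbit.

\subsection{Reminder on the untwisted Gaiotto equivalence}
Let $\dim V_1=M$ and $\dim V_2=N$. Put
\[
\cG=\GL(V_1)\times\GL(V_2),\qquad \god=\Hom(V_1,V_2)\times\Hom(V_2,V_1),\qquad \fB=\CC[\god].
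\]
Grade $\fB$ by placing the linear functions on the two factors in degrees $c$ and $2-c$. Changing the integer $c$ twists the grading by a central cocharacter of $\cG$. This changes none of the equivariant categories below, so we use the value dictated by our normalization of convolution.

The basic object $E^\sph\in\cC^\sph$ is $\Av_!$ of the delta sheaf at $\bO^N$ if $M<N$, and the constant sheaf on $\{1\}\times\bO^N$ if $M=N$. We use the following result as an input.

\begin{thm}[\cite{BFGT} for $M\ge N-1$; {\cite[Theorem 1.4.1, \S4.3]{TY}}]\label{sph}
The category $\cC^\sph$ is equivalent to the category of perfect $\cG$-equivariant DG modules over $\fB$. The equivalence commutes with the Satake action of $\Rep(\cG)$ and takes $E^\sph$ to $\fB$.
\end{thm}

The last assertion is explicit in \cite{BFGT}. It persists through the induction in \cite{TY}, each step of which is convolution with the basic object for $(M-1|M)$ on one side and with the free module of rank one on the other.

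\subsection{The Iwahori version}
Identify $\cg=\operatorname{Lie}\cG$ with its dual by the trace form, and define $\mu\colon\god\to\cg$ by $\mu(a,b)=(ba,ab)$. Let $\tg\to\cg$ be the Grothendieck--Springer map. The \emph{mirabolic Steinberg scheme} is the derived fibre product
\[
\St=\god\times_{\cg}\tg .
\]
It classifies pairs $(a,b)$ together with a flag in $V_1$ stable under $ba$ and a flag in $V_2$ stable under $ab$. It is a classical scheme exactly when $N-M\le1$.

Let $\Coh^\gr(\St)$ be the category of bounded coherent $\cG\times\Gm$-equivariant complexes, where $\Gm$ acts by the grading above. The $\cG$-equivariant Hom complex between two such objects has an internal grading, $\RHom^\gr=\bigoplus_j\RHom^\gr_j$. The \emph{shearing} of the category is the thick hull of the DG category with the same objects and with Hom complexes $\bigoplus_j\RHom^\gr_j[-j]$, cf.\ \cite[Appendix A]{AG}. We denote it by $\Coh^{\cG}(\St^\bullet)$. This is the meaning we give to coherent complexes on the shifted DG scheme of \cite{BFGT,TY}.

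Let $\cC^\Sat\subset\cC$ be generated by the objects $P*X$, where $X\in\cC^\sph$ and $P$ is a kernel on $I\backslash G(\bF)/K$. Our main result is the following.

\begin{thm}\label{main}
For all $0\le M\le N$ there is an equivalence of DG categories
\[
\cC\simeq\Coh^{\cG}(\St^\bullet).
\]
It is the shearing of an equivalence $\Phi\colon\cC^\gr\to\Coh^\gr(\St)$, where $\cC^\gr$ is the graded version of $\cC$ defined in \S\ref{weights}. Moreover:
\begin{enumerate}
\item[a)] $\Phi$ takes $r^*(\IC_V*E^\sph)$ to $V\otimes\cO_\St$, and $\cC^\Sat$ corresponds to the perfect complexes.
\item[b)] For each $w$, $\Phi$ intertwines $\nabla_w*-$ with the affine braid group functor $T_w$ of \S\ref{hecke}. In particular, Wakimoto sheaves act as line bundles.
\item[c)] $\cC$ is generated by $\cH*E$, for the single object $E$ defined in \S\ref{clean}.
\end{enumerate}
\end{thm}

This proves \cite[Conjecture 1.7.1]{TY} for $M<N$ and \cite[Conjecture 1.4.1]{BFGT} for $M=N$. Both are analogues of Bezrukavnikov's equivalence \cite{B}.

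\subsection{Earlier work}
The closest result is due to Lin, Pham and Yu \cite{LPY}. For a class of smooth affine spherical varieties satisfying the unramified conjecture, they identify $\cC^\Sat$ with perfect complexes. This covers $M=N-1$. As soon as $N\ge2$, the scheme $\St$ is singular and $\cC^\Sat$ is a proper subcategory of $\cC$.

In \cite[Theorem 1.1.7]{TY2}, Travkin and Yang treat twisted D-modules, under conditions on the twist. They identify the subcategory generated by averages of Wakimoto sheaves with the category $\cO$ of a mixed quantum supergroup. The coherent description of the whole untwisted category appears there as Conjecture 1.1.4. To our knowledge it was available only for $N=1$, and for $M=0$, where it is Koszul dual to the theorem of \cite{AB}.

\subsection{Strategy of the proof}
There are three steps.

The first step, in \S\ref{compat}, identifies $\cC^\Sat$ with perfect complexes for all $M\le N$. It is a graded form of the tensor product argument of \cite{LPY}. Taking Hom from $\cC^\Sat$ then defines $\Phi$. The idea of passing from perfect to coherent complexes in this way comes from \cite{B}.

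The second step, in \S\ref{ff}, is full faithfulness. We approximate the unit of $\cH$ by kernels that factor through the spherical level. The errors are extensions of standard sheaves of growing length, and a support estimate (Lemma \ref{support}) shows that they eventually contribute nothing.

The third step, in \S\ref{surj}, is essential surjectivity. Weight inequalities force the image of one explicit object to be a Cohen--Macaulay sheaf, and in fact a vector bundle on a smooth component of $\St$. A singular support computation (Proposition \ref{gen}) shows that any such bundle generates all coherent complexes under the Hecke action.

\section{Coherent side}

\subsection{Hecke functors}\label{hecke}
Let $\cB$ be the flag variety of $\cG$, and put
\[
d=\dim\cB,\qquad \epsilon=\tbinom{N-M}2,\qquad\text{so that}\quad d-\epsilon=MN-M .
\]
We have projections $p\colon\St\to\god$ and $q\colon\St\to\tg$, and the eigenvalue map $\tg\to\ct$. Line bundles are normalized so that $\cO(\lambda)$ is ample on $\cB$ for regular dominant $\lambda$. Shifts of the internal grading are suppressed in isomorphisms.

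For a finite simple reflection $s$, let $\tg_s$ be the partial Grothendieck--Springer space and $\St_s=\god\times_{\cg}\tg_s$. The map $\pi_s\colon\St\to\St_s$ is proper and quasi-smooth, and $\pi_s^!\simeq\pi_s^*$. Put
\[
\Theta_s=\pi_s^*\pi_{s*},\qquad T_s=\Cone(\mathrm{id}\to\Theta_s).
\]
The same formulas define functors on $\tg$. By \cite{BR}, the $T_s$ and the line bundles give an action of the extended affine braid group there, with kernels on $\tg\times_{\cg}\tg$. By base change it acts on $\Coh^\gr(\St)$. Let $T_w$ be the functor given by the positive lift of $w$. For dominant $\lambda$ we have $T_{t_\lambda}=-\otimes\cO(\lambda)$.

The stack $\St/\cG$ is the quotient of an affine derived scheme by a Borel subgroup $\check B$. Hence line bundles generate its perfect complexes.

\subsection{Components}
Fix the standard flags $V_1^\bullet$ and $V_2^\bullet$. Let $Y\subset\god$ be the classical scheme of pairs with $ba$ and $ab$ upper triangular. The classical scheme underlying $\St$ is $\cG\times^{\check B}Y$. Let $f\colon Y\to\CC^M$ record the diagonal of $ba$, and let $Y^\circ$ be the open subset where its entries are distinct and nonzero.

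For an injection $\sigma\colon\{1,\dots,M\}\to\{1,\dots,N\}$, let $\Gamma_\sigma\subset\ct=\CC^M\times\CC^N$ be the subspace
\[
\Gamma_\sigma=\{(y,z): z_{\sigma(j)}=y_j\text{ for all }j,\ z_i=0\text{ for }i\notin\operatorname{im}\sigma\}.
\]
If $\sigma$ is increasing, put $\tau(i)=\#\{j:\sigma(j)\le i\}$ and
\[
Z_\sigma=\{(a,b): a(V_1^{\tau(i)})\subset V_2^i,\ b(V_2^i)\subset V_1^{\tau(i)}\text{ for all }i\}.
\]
This is a $\check B$-stable linear subspace contained in $Y$. Its dimension is $\sum_j\sigma(j)+\sum_j(N-\sigma(j)+1)=MN+M$. We use the same symbol for the smooth subvariety $\cG\times^{\check B}Z_\sigma$ of $\St$.

\begin{lem}\label{comp}
\textup{a)} The fibres of $f$ have dimension at most $MN$. So $Y$ has codimension at least $d-\epsilon$ in $\god$.

\textup{b)} $Y^\circ$ is reduced, and is a disjoint union of open subschemes $Y_\sigma$ lying over the $\Gamma_\sigma$. If $\sigma$ is increasing, then $Y_\sigma\subset Z_\sigma$.
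\end{lem}

\begin{proof}
a) On $f^{-1}(0)$ both $ba$ and $ab$ are strictly upper triangular. This says that $b$ is conormal to the $\check B$-orbit of $a$. There are finitely many such orbits, so $\dim f^{-1}(0)=MN$. The other fibres are no larger, since $f$ is homogeneous.

b) Suppose that $ba$ has distinct nonzero eigenvalues. Then $V_2=\operatorname{im}a\oplus\ker b$ and $ab$ is semisimple. \'Etale locally on this open subset of $\god$ the eigenspaces are subbundles, and a flag over any base is stable if and only if it is compatible with them. So $Y^\circ$ is smooth. Define $\sigma(j)$ as the position of the $j$-th diagonal entry of $ba$ on the diagonal of $ab$.

A point of $Y_\sigma$ is $\check B$-conjugate to one with $ba$ and $ab$ diagonal. There $a$ and $b$ exchange the lines $\CC e_j$ and $\CC e_{\sigma(j)}$, and $b$ kills the other basis vectors. Such a point lies in $Z_\sigma$ if $\sigma$ is increasing.
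\end{proof}

\subsection{A Cohen--Macaulay criterion}

\begin{prop}\label{cm}
Let $0\ne\Omega\in\Coh^\gr(\St)$ satisfy
\[
\Omega\in D^{\le0},\qquad \RcHom(\Omega,\cO_\St)\in D^{\le-\epsilon}.
\]
Suppose that its support lies over an irreducible subvariety $\Gamma\subset\ct$ of dimension $M$. Then $\Gamma=\Gamma_\sigma$ for some $\sigma$. If $\sigma$ is increasing, then $\Omega$ is the direct image of a vector bundle on $Z_\sigma$.
\end{prop}

\begin{proof}
Restrict $\Omega$ to the fibre over the standard flags, and let $X$ be its direct image on $\god$. This fibre is a derived zero locus of $d$ equations. So Grothendieck duality gives $\RcHom(X,\cO_{\god})\in D^{\le d-\epsilon}$.

On the other hand, $X$ lies in $D^{\le0}$ and is supported in codimension at least $d-\epsilon$. Hence $\RcHom(X,\cO_{\god})\in D^{\ge d-\epsilon}$. The dual of $X$ is therefore a sheaf in degree $d-\epsilon$, and dualizing again gives $X\in D^{\ge0}$. Thus $X$ is a Cohen--Macaulay sheaf of dimension $MN+M$. Being a sheaf, it is a module over $\cO_Y$.

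By Lemma \ref{comp} a), every associated point of $X$ maps to the generic point of $\CC^M$. So it lies in some $Y_\sigma$ and maps to the generic point of $\Gamma_\sigma$. This forces $\Gamma=\Gamma_\sigma$, and $\sigma$ is the same for all associated points.

If $\sigma$ is increasing, the ideal of $Z_\sigma$ kills $X$ at its associated points by Lemma \ref{comp} b). Hence it kills $X$. A maximal Cohen--Macaulay sheaf on the smooth variety $Z_\sigma$ is locally free.
\end{proof}

\subsection{Generation}

\begin{prop}\label{gen}
Let $\cI\subset\Coh^\gr(\St)$ be a thick subcategory stable under grading shifts, twists by line bundles, and all $\Theta_s$. Suppose that it contains a nonzero vector bundle on $Z_\sigma$ for one increasing $\sigma$. Then $\cI=\Coh^\gr(\St)$.
\end{prop}

We use the following facts about singular support on quasi-smooth quotient stacks \cite[\S\S3.3, 7.6, 7.8, 8.4]{AG}. In them, generation is under colimits and the subsets are closed and conical.
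\begin{enumerate}
\item $\IndCoh_{\Sigma\cup\Sigma'}$ is generated by $\IndCoh_\Sigma$ and $\IndCoh_{\Sigma'}$.
\item If $g$ is proper and schematic, then $g_*\IndCoh_\Sigma$ generates $\IndCoh_{\Sigma'}$, where $\Sigma'$ is the projection of $\Sing(g)^{-1}(\Sigma)$.
\item If $g$ is quasi-smooth and schematic, then $g^*\IndCoh_\Sigma$, tensored with perfect complexes, generates $\IndCoh_{\Sigma'}$, where $\Sigma'$ is the image under $\Sing(g)$ of the pullback of $\Sigma$.
\end{enumerate}

A point of $\Sing(\St)$ is a point $(a,b,V_1^\bullet,V_2^\bullet)$ of $\St$ together with endomorphisms $x_i$ of $V_i$ such that
\begin{equation}\label{sing}
x_iV_i^j\subset V_i^{j-1},\qquad x_2a=ax_1,\qquad x_1b=bx_2 .
\end{equation}
Here we have identified the obstruction covectors with the nilradical, changing the sign of $x_1$. The space $\Sing(\St_s)$ has the same description with a partial flag, and $\Sing(\pi_s)$ is the inclusion of nilradicals.

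An \emph{$s$-move} keeps $(a,b,x_1,x_2)$ fixed and changes the step $V_i^j$ corresponding to $s$. It is allowed when $x_iV_i^{j+1}\subset V_i^{j-1}$ and the new point still lies in $\Sing(\St)$.

\begin{lem}\label{moves}
Let $\sigma$ be increasing. Every point of $\Sing(\St)$ is joined to a point over $Z_\sigma$ by a bounded number of moves.
\end{lem}

\begin{proof}
We first find flags that satisfy \eqref{sing} and give a point of $Z_\sigma$. Regard $(V_1,V_2)$ as a module over $a,b,x_1,x_2$. We need a filtration whose quotients have dimensions $(0,1)$ and $(1,1)$ in the order prescribed by $\sigma$. By induction it is enough to find the first submodule.

If the first dimension is $(0,1)$, then $N>M$. So $\ker b\neq0$, and we take a line in $\ker b\cap\ker x_2$. If it is $(1,1)$, choose an eigenvector $u\in\ker x_1$ of $ba$ and an eigenvector $v\in\ker x_2$ of $ab$. Take the submodule spanned by $(u,au)$ if $au\ne0$. Otherwise take the one spanned by $(bv,v)$ if $bv\ne0$, and by $(u,v)$ if $bv=0$.

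It remains to connect two flags $V^\bullet$ and $V'^\bullet$ in one of the two spaces. Both are stable under an operator $y$ and lowered by a nilpotent $x$ commuting with $y$. If $V^1=V'^1$, use induction in the quotient. Otherwise the plane $V^1+V'^1$ is $y$-stable and killed by $x$. Extend it to a chain of subspaces of dimensions $2,3,\dots$, stable under $y$ and lowered by $x$. Inserting $V^1$ or $V'^1$ gives two flags that differ by one move. Each is joined to the corresponding original flag by induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gen}]
Let $\Omega$ be the given bundle. Line bundles generate the equivariant perfect complexes on $Z_\sigma$, and $\cO_{Z_\sigma}$ is a summand of $\Omega\otimes\Omega^\vee$. So $\cI$ contains the direct images of all perfect complexes on $Z_\sigma$.

Call $\Sigma\subset\Sing(\St)$ \emph{attained} if $\IndCoh_\Sigma\subset\Ind\cI$. By (2), the whole part of $\Sing(\St)$ over the smooth variety $Z_\sigma$ is attained. If $\Sigma$ is attained, then so is the set of results of $s$-moves from $\Sigma$, by (2) and (3) applied to $\pi_s$. By Lemma \ref{moves} and (1), all of $\Sing(\St)$ is attained. Now pass to compact objects.
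\end{proof}

\section{D-module side}

\subsection{Compact models}
In this subsection $M<N$. We replace $U(\bF)$ by compact groups, following Raskin's treatment of the case $M=0$ \cite{R}. Put $\alpha_i=\max(0,i-M-1)$ and $D_n=\diag(t^{n\alpha_i})$. For $n\ge1$ let
\[
H_n=D_n\{g\in\GL_N(\bO): g\bmod t^n\in U(\bO/t^n)\}D_n^{-1}.
\]
This group is pro-unipotent, and the formula for $\chi$ defines a character of it. The pair $(H_n,\chi)$ is normalized by $\GL_M(\bO)$. We have $H_n=H_n^-\cdot(H_n\cap U(\bF))$, where $H_n^-$ is the intersection with the opposite parabolic subgroup. The groups $H_n^-$ decrease to $1$.

Let $\cW$ and $\cW_n$ be the categories of all D-modules on $\Fl_N$ that are equivariant for $(U(\bF),\chi)$ and $(H_n,\chi)$ respectively.

\begin{lem}\label{model}
The functor $\Av_!\colon\cW_n\to\cW$ is defined and fully faithful. Every $F\in\cC$ equals $\Av_!F_n$ for all large $n$, where $F_n$ is an $I_M$-equivariant bounded coherent complex with bounded support.
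\end{lem}

\begin{proof}
For $M+1\le m\le N$, let $U^{(m)}\subset U$ consist of the matrices whose first $m$ columns are those of the identity. Let $\cW^{(m)}$ be the category of $(U^{(m)}(\bF),\chi)$-equivariant D-modules. So $\cW^{(M+1)}=\cW$ and $\cW^{(N)}=D(\Fl_N)$. Put $A_m=H_n\cap\GL_m(\bF)$, and let $A'_m\subset A_m$ be the subgroup with last row $e_m^*$. It acts on $\cW^{(m)}$.

For $m\ge M+2$ we have
\[
A'_m=\Lambda\rtimes A_{m-1},\qquad \Lambda=\bigoplus_{j<m}t^{-n(\alpha_m-\alpha_j)}\bO e_j .
\]
Since $\alpha_m=\alpha_{m-1}+1$, the last rows of the elements of $A_{m-1}$ form exactly the coset $e^*_{m-1}+\Lambda^\perp$. So $A_{m-1}$ acts transitively on this coset, with stabilizer $A'_{m-1}$.

Fourier transform in the $m$-th column makes $\cW^{(m)}$ a category over $(\bF^{m-1})^*$. Its $(\Lambda,\chi)$-invariants are the objects supported on this coset, and $\cW^{(m-1)}$ is its fibre at $e^*_{m-1}$. Equivariant objects over a homogeneous space are the same as objects of one fibre that are equivariant for the stabilizer. Hence $*$-averaging is an equivalence
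\[
(\cW^{(m-1)})^{A'_{m-1},\chi}\xrightarrow{\ \sim\ }(\cW^{(m)})^{A'_m,\chi}.
\]
These facts are \cite[Theorems 5.2.11 and 6.4.2]{Ber}, used as in \cite[\S3.11]{TY}.

Composing these equivalences identifies the full subcategory $\cW^{A'_{M+1}}$ of $\cW$ with $D(\Fl_N)^{A'_N,\chi}$. The latter contains $\cW_n$ as a full subcategory. So $\Av_*\colon\cW\to\cW_n$ has a fully faithful left adjoint, which is $\Av_!$.

On $\cW$ the functor $\Av_*$ is averaging over $H_n^-$. Its kernels therefore decrease with $n$. Their intersection is zero, because each compact object of $D(\Fl_N)$ is $H_n^-$-equivariant for large $n$. So the images of the $\cW_n$ increase and generate $\cW$ under colimits, and each compact object of $\cW$ comes from a compact object of some $\cW_n$. The functors commute with $\GL_M(\bO)$, so $I_M$-equivariant structures descend.
\end{proof}

\subsection{Orbits}
For $M<N$ put $\gamma(z)=\diag(z^{-\alpha_i})$. This cocharacter commutes with $\GL_M$ and scales $\chi$ with weight one. For a $\gamma$-fixed point $y\in\Fl_N$, let $\Delta^y$ be $\Av_!$ of the $!$-extension of the constant sheaf on $I_My$.

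\begin{lem}\label{orbits}
For $M<N$, the category $\cC$ is generated by the $\Delta^y$. For $M=N$, it is generated by pullbacks of standard sheaves on $I_N$-orbits in the spaces $\Fl_N\times(\bF^N/t^k\bO^N)$.
\end{lem}

\begin{proof}
The orbits for $M=N$ are classified in \cite{T}; we recall what we need. The stabilizer in $I_N$ of a torus-fixed point of $\Fl_N$ is the unit group of an order in $\End(\bF^N)$ containing the diagonal matrices. Submodules of $\bF^N$ over this order are spanned by monomials, so there are finitely many between two lattices. The unit group acts transitively on the generators of a cyclic submodule. Hence each bounded set meets finitely many orbits. The stabilizers are open in affine spaces, so they are connected. This settles the case $M=N$.

Now let $M<N$. On a bounded subset of $\Fl_{M+1}$ the column $t^k\bO^M$ acts trivially for large $k$. The group $I_M\ltimes t^k\bO^M$ is conjugate to the stabilizer of $e^*_{M+1}$ in $I_{M+1}$. By the previous paragraph, applied to covectors, this bounded set meets finitely many $I_M$-orbits.

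The $U(\bF)$-orbits in $\Fl_N$ are the fibres of $y\mapsto\lim_{z\to0}\gamma(z)y$, and the components of the fixed locus are components of $\Fl_{M+1}$. So each bounded subset of $\Fl_N$ meets finitely many orbits of $I_M\ltimes U(\bF)$. The stabilizers are again connected.

It follows that the $\Delta^y$ generate $\cW^{I_M}$ under colimits. In particular every $F\in\cC$ is ind-holonomic, and so the coherent complex $F_n=\Av_*F$ of Lemma \ref{model} is holonomic. Filter $F_n$ by the $!$-extensions of its restrictions to the finitely many orbits that meet its support. Applying $\Av_!$ to one piece gives the $!$-extension from a single orbit of an equivariant complex with finite-dimensional stalk. As the stabilizer is connected, this is a finite extension of shifts of the corresponding $\Delta^y$.
\end{proof}

\subsection{A support estimate}

\begin{lem}\label{support}
Let $F,F'\in\cC$, and let $w$ run over the non-extended affine Weyl group of one of the two factors of $G$. Then $\RHom(\Delta_w*F,F')=0$ for all but finitely many $w$.
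\end{lem}

\begin{proof}
The object $\Delta_w*F$ is a $!$-direct image. So the complex vanishes if the double coset of $w$ moves no point of the support of $F$ into the support of $F'$. When the supports are bounded in $\Fl_N$, this holds for almost all $w$. That settles the case $M=N$. It also settles the factor $\GL_N$ for $M<N$: by Lemma \ref{model} we may compute with $F_n$ and $F'_n$, because $\Av_!$ commutes with convolution.

For the factor $\GL_M$, adjunction lets us replace $F$ by $F_n$. Choose $k$ such that $L\cap\bF^M\subset t^{-k}\bO^M$ on the support of $F_n$, and $L\supset t^k\bO^M$ on the support of $F'_n$. The second condition is closed and $U(\bF)$-invariant, so it also holds on the support of $F'$. If $g\in\GL_M(\bF)$ moves a point of the first support into the second, then $g^{-1}t^k\bO^M\subset t^{-k}\bO^M$. The elements $g$ with this property and with unit determinant form a bounded set.
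\end{proof}

\subsection{Two clean objects}\label{clean}
For $M=N$, let $E\in\cC$ be the constant sheaf on $\{1\}\times\bO^N$. For $M<N$, put $v_i=t^{\alpha_i}e_i$ and $L_0=\bigoplus\bO v_i$. Let $y_0\in\Fl_N$ be the lattice $L_0$ with the flag given by the ordered basis
\[
v_1,\dots,v_M,\ v_N,v_{N-1},\dots,v_{M+1}.
\]
This point is fixed by $I_M$ and by $\gamma$. Put $E=\Av_!\delta_{y_0}$.

\begin{lem}\label{cl}
\textup{a)} For $M<N$, each of $E^\sph$ and $E$ is the $*$-extension of a rank one object on one $U(\bF)$-orbit.

\textup{b)} $\End^\bullet(E^\sph)=H^\bullet_{\GL_M}(\pt)$ and $\End^\bullet(E)=H^\bullet_{I_M}(\pt)$.

\textup{c)} $B_s*E=0$ for the simple reflections $s_{M+1},\dots,s_{N-1}$ of $\GL_N$.
\end{lem}

\begin{proof}
The case $M=N$ is clear, so let $M<N$. Call a point \emph{relevant} if $\chi$ is trivial on its stabilizer in $U(\bF)$. The stabilizer of $L_0$ acts on the flags in the span of $v_{M+1},\dots,v_N$ through a maximal unipotent subgroup of $\GL_{N-M}$. The character $\chi$ comes from a nondegenerate character of that subgroup. So among these flags only the big cell, which is the orbit of $y_0$, is relevant. No point of a proper partial flag variety of this span is relevant. This gives c) and b), the case of $E^\sph$ being similar.

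For a), we must show that the boundary of $U(\bF)y_0$ has no relevant point. Let $L$ be the lattice underlying a relevant point of the closure. Then $L\supset\bO^{M+1}$. For $i\ge M+1$ write $e_i^*(L\cap\bF^i)=t^{\beta_i}\bO$, so that $\beta_{M+1}\le0$.

For $M+1\le i<N$, choose $v\in L\cap\bF^i$ with $e_i^*(v)=t^{\beta_i}$. Choose also a functional $\varphi\colon L\to\bO$ that vanishes on $\bF^i$ and satisfies $\varphi(e_{i+1})=t^{-\beta_{i+1}}$. For $h\in t\bO$, the element $1+hv\otimes\varphi$ lies in $U(\bF)$ and fixes our point. The value of $\chi$ on it is $\Res(ht^{\beta_i-\beta_{i+1}})$. Relevance gives $\beta_{i+1}\le\beta_i+1$, so $\beta_i\le\alpha_i$ for all $i$.

Since $L$ and $L_0$ lie in the same component of $\Gr_N$,
\[
\sum_{i\ge M+2}\beta_i-\dim\big((L\cap\bF^{M+1})/\bO^{M+1}\big)=\sum_{i\ge M+2}\alpha_i .
\]
So all the inequalities are equalities, and $L\in U(\bF)L_0$. The first paragraph now shows that the point lies in $U(\bF)y_0$. For $E^\sph$ the same argument applies with $h\in\bO$ and with all $\alpha_i$ replaced by $0$.
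\end{proof}

\subsection{Weights}\label{weights}
On quotient stacks of finite type, the six operations lift to mixed Hodge modules at the DG level \cite{Tu}. Hom complexes between such objects carry mixed Hodge structures. Deligne's splitting turns the weight filtration into a grading that is compatible with tensor products, and so with composition.

We place the weight $j$ part of $\Hom^i$ in cohomological degree $i-j$ and internal degree $j$, and call the result $\RHom^\gr$. Shearing it recovers $\RHom$. Adjoining formal shifts of the internal grading and taking the thick hull gives a graded category; this is the Hodge analogue of \cite{HL}. The basic property is:
\begin{equation}\label{wt}
X\text{ of weights}\le0,\ X'\text{ of weights}\ge0\quad\Longrightarrow\quad\RHom^\gr(X,X')\in D^{\le0}.
\end{equation}
We normalize IC kernels to have weight $0$. Then $\Delta_w$ has weights $\le0$ and $\nabla_w$ has weights $\ge0$. Convolution preserves both conditions.

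For $M\ge N-1$ this applies directly to $\cC$ and $\cC^\sph$. For $M<N-1$ we remove the exponential by the Kirillov model \cite[Appendix A]{GL}. Let $U^0=\ker\chi$, so that $U(\bF)/U^0=\Ga$. The functor
\[
\Kir=\Av_*^{\gamma(\Gm)}\colon\cW^{I_M}\longrightarrow D(\Fl_N)^{\Gm\times I_M}
\]
is fully faithful, because Fourier transform for $\Ga$ turns it into $*$-extension along $\Gm\subset\mathbb A^1$. It commutes with convolution. Its left adjoint $\Pi$ forgets the $\Gm$-equivariance and applies $\Av_!$. We have
\begin{equation}\label{kir}
\Kir\,\Pi X=\Cone\big(\Av_*^{\Ga}\Av_!^{U^0}X\to\Av_!^{U^0}X\big).
\end{equation}

If $X$ is a mixed Hodge complex with bounded support, \eqref{kir} gives $\Kir\,\Pi X$ a mixed structure. Its $!$-restriction to a bounded closed set is a bounded complex. Indeed, $H_n^-$ acts trivially on that set for large $n$, so the restriction can be computed from the model in Lemma \ref{model}. Thus the complexes
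\[
\RHom(\Pi X',\Pi X)=\RHom(X',\Kir\,\Pi X)
\]
are graded, compatibly with composition and convolution. Let $\cC^\gr$ be the resulting graded category, and treat $\cC^\sph$ in the same way. In all cases the shearing of $\cC^\gr$ is $\cC$, by Lemma \ref{orbits}.

\begin{lem}\label{ineq}
Let $X,X'\in\{E^\sph,E\}$, and let $Q$ be a mixed kernel of weights $\le0$ from the level of $X$ to that of $X'$. Then $\RHom^\gr(Q*X,X')\in D^{\le0}$.
\end{lem}

\begin{proof}
For $M\ge N-1$ both objects are pure of weight $0$, and \eqref{wt} applies. Otherwise $X=\Pi\delta$ for a delta sheaf $\delta$, and our complex is $\RHom^\gr(Q*\delta,\Kir X')$. The object $Q*\delta$ has bounded support and weights $\le0$.

The character $\chi$ induces a function on the orbit carrying $X'$. By \eqref{kir}, the restriction of $\Kir X'$ to this orbit is the $!$-pullback along this function of $\Cone(\CC_{\mathbb A^1}\to\delta_0)$. This cone has weights $0$ and $1$. By Lemma \ref{cl} a), $\Kir X'$ is the $*$-extension of this restriction. So its $!$-restrictions to bounded sets have weights $\ge0$, and \eqref{wt} applies.
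\end{proof}

\section{Compatibility of actions}\label{compat}

\subsection{Pure kernels}
Let $\cS$ and $\cM$ be the additive categories of finite sums of grading shifts of IC sheaves on $K\backslash G(\bF)/K$ and $I\backslash G(\bF)/K$ respectively. By pointwise purity, $\RHom^\gr$ between their objects lies in degree $0$, so they are ordinary categories. By the decomposition theorem, $\cS$ is monoidal and $\cM$ is a right $\cS$-module. Also $\cM$ is stable under the $B_s$, and under $\Delta_\omega$ for $\omega$ of length zero. Put $R=H^\bullet_I(\pt)=\CC[\ct]$.

\begin{prop}[{\cite[Theorems 4, 5]{BF}, \cite[Theorem 1.4]{MR}}]\label{mr}
\textup{a)} Geometric Satake extends to a monoidal equivalence of $\cS$ with the category of finite sums of grading shifts of the modules $V\otimes\CC[\cg]$, $V\in\Rep(\cG)$.

\textup{b)} There is a fully faithful functor $\Psi\colon\cM\to\Coh^\gr(\tg)$ taking the delta sheaf at the base point to $\cO$. Its image generates, and has no Ext in nonzero degrees.

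\textup{c)} $\Psi$ is $R$-linear and $\cS$-linear. It intertwines $B_s$ with $\Theta_s$, together with the unit maps from the identity, and $\Delta_\omega$ with $T_\omega$, as $\cS$-linear functors.
\end{prop}

Part c) comes from the way a) and b) are constructed. Both compare equivariant cohomology $\mathbb H$ with restriction $\kappa$ to the Kostant slice. These are fully faithful functors to modules over $R^W$, respectively $R$, with an action of the Lie algebra of the regular centralizer.

In \cite{MR}, both $B_s$ and $\Theta_s$ become $R\otimes_{R^s}-$, and both $\Delta_\omega$ and $T_\omega$ become twisting by $\omega$. The two unit maps become nonzero multiples of the lowest degree bimodule map $R\to R\otimes_{R^s}R$. The K\"unneth formula and the monoidality of restriction give
\[
\mathbb H(P*S)=\mathbb H(P)\otimes_{R^W}\mathbb H(S),\qquad
\kappa(X\otimes X')=\kappa(X)\otimes_{R^W}\kappa(X'),
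\]
where $X'$ is pulled back from $\cg$. These isomorphisms are associative and commute with the operations on the left. Full faithfulness of $\mathbb H$ and $\kappa$ then gives c).

\subsection{The moment map}
By Theorem \ref{sph},
\[
\fB=\bigoplus_V\Hom^\bullet(E^\sph,\IC_V*E^\sph)\otimes V^* .
\]
The action of $\cS$ on $E^\sph$ therefore gives a $\cG$-equivariant graded homomorphism $\CC[\cg]\to\fB$, that is, a map $\nu=(\nu_1,\nu_2)\colon\god\to\cg$.

\begin{lem}\label{moment}
\textup{a)} $\nu=\phi\circ\mu$ for a $\cG$-equivariant linear automorphism $\phi$ of $\cg$.

\textup{b)} The complexes $\RHom^\gr(E^\sph,\IC_V*E^\sph)$ lie in degree $0$.
\end{lem}

\begin{proof}
For $M=0$ there is nothing to prove, so let $M\ge1$.

a) By equivariance and degree, $\nu_i$ is a linear combination of $\mu_i$ and the scalar $\tr(ab)$. On invariants, $\nu$ induces the map $H^\bullet_G(\pt)\to\End^\bullet(E^\sph)=H^\bullet_{\GL_M}(\pt)$. This is restriction along the diagonal embedding of $\GL_M$, so it is surjective on each factor. In particular $\tr\nu_i\neq0$.

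It remains to see that $\nu_i$ is not scalar when $\dim V_i\ge2$. If it were, the image of the corresponding factor would be generated by $\tr(ab)$. For $M\ge2$ this contradicts surjectivity. For $M=1$ and $N\ge2$ we would have $\det\nu_2\neq0$, whereas the top Chern class of $\GL_N$ restricts to zero on $\GL_1$.

b) The weights define a $\cG$-invariant algebra grading of $\fB$. Each of the two spaces of generators has multiplicity one in its cohomological degree, so it is homogeneous. By Lemma \ref{ineq}, both lie in degrees $\le0$ of $\RHom^\gr$. The function $\tr(ab)$ is the image of a Chern class, so it lies in degree $0$. Hence both spaces of generators lie in degree $0$.
\end{proof}

The automorphism $\phi$ lifts to $\tg$ and to each $\tg_s$, and commutes with the $T_w$. After composing the equivalences of Proposition \ref{mr} with it, we may assume that $\nu=\mu$. This changes the identification $R=\CC[\ct]$ by a $W$-equivariant linear automorphism.

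Let $\cN$ be the additive category of sums of grading shifts of the objects $\IC_V*E^\sph$. We have identified it, as an $\cS$-module, with the category of sums of shifts of the $V\otimes\fB$, on which $\cS$ acts through $\mu^*$.

\subsection{The Satake subcategory}
Let $\cC^{\gr,\Sat}\subset\cC^\gr$ be generated by the $P*X$ with $P\in\cM$ and $X\in\cN$. Its shearing is $\cC^\Sat$, by Theorem \ref{sph}.

\begin{prop}\label{sat}
There is an $R$-linear equivalence $\cC^{\gr,\Sat}\simeq\Perf^\gr(\St)$ taking $P*X$ to $q^*\Psi(P)\otimes p^*X$. It intertwines $\nabla_w$ with $T_w$.
\end{prop}

\begin{proof}
For $P,P'\in\cM$, the object $[P,P']=P^\vee*P'$ of $\cS$ represents the functor $S\mapsto\Hom(P*S,P')$. Define a category $\cP$ whose objects are the pairs $(P,X)\in\cM\times\cN$, with
\[
\Hom_\cP\big((P,X),(P',X')\big)=\Hom_\cN(X,[P,P']*X').
\]
Composition uses the maps $[P,P']*[P',P'']\to[P,P'']$. The evaluation maps $P*[P,P']\to P'$ make $(P,X)\mapsto P*X$ and $(P,X)\mapsto q^*\Psi(P)\otimes p^*X$ into functors from $\cP$ to the two homotopy categories.

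For the first functor, adjunction gives
\[
\RHom^\gr(P*X,P'*X')=\RHom^\gr(X,[P,P']*X').
\]
This lies in degree $0$ by Lemma \ref{moment}.

For the second functor, consider the direct image of $\RcHom(\Psi P,\Psi P')$ on $\cg$. By Proposition \ref{mr} it is the free module corresponding to $[P,P']$. Indeed, the evaluation map identifies the complexes of maps from each $V\otimes\CC[\cg]$ into these two objects. Base change along $\mu$ now gives the same formula for $\RHom^\gr$ on $\St$.

Thus both images are full DG subcategories equivalent to the ordinary category $\cP$. The first generates $\cC^{\gr,\Sat}$. The second generates $\Perf^\gr(\St)$, because $q$ is affine. This gives the equivalence.

Functors that preserve $\cP$, and transformations between them, are determined by their restrictions to the ordinary category $\cP$. By Proposition \ref{mr} c), the equivalence therefore matches the $R$-actions, $\Delta_\omega$ with $T_\omega$, and the unit map of $B_s$ with that of $\Theta_s$. Taking cones, it matches $\nabla_s$ with $T_s$. In type A, each affine simple reflection is conjugate to a finite one by an element of length zero. So the equivalence matches $\nabla_w$ with $T_w$ for every $w$.
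\end{proof}

\subsection{The functor}
Let $\iota\colon\Ind\cC^{\gr,\Sat}\to\Ind\cC^\gr$ be the inclusion. Its right adjoint defines
\[
\Phi\colon\cC^\gr\longrightarrow\Ind\cC^{\gr,\Sat}=\QCoh^\gr(\St).
\]
The subcategory $\cC^{\gr,\Sat}$ is stable under the Hecke functors and their adjoints. So $\Phi$ is $R$-linear and intertwines $B_s$ with $\Theta_s$ and $\nabla_w$ with $T_w$.

\begin{lem}
$\Phi$ takes values in $\Coh^\gr(\St)$.
\end{lem}

\begin{proof}
For $P\in\cM$, the $\fB$-module $p_*\RcHom(q^*\Psi P,\Phi F)$ equals
\[
\bigoplus_V\RHom^\gr(\IC_V*E^\sph,P^\vee*F)\otimes V .
\]
Its total cohomology is finitely generated by Theorem \ref{sph}, since $P^\vee*F\in\cC^\sph$. The objects $\Psi P$ generate $\Coh^\gr(\tg)$, so $p_*(\Phi F\otimes\cO(\lambda))$ is bounded and coherent for every $\lambda$. The structure sheaf of the diagonal of $\cB$ lies in the thick subcategory generated by external products of line bundles. Hence the direct image of $\Phi F$ on $\god\times\cB$ is bounded and coherent.
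\end{proof}

\section{Proof of the main theorem}

\subsection{Approximation of the unit}
Fix one factor $\GL_m$ of $G$. Let $\cH_m$ be its Iwahori Hecke category, with unit $\delta$. Let $\cH_m^\Sat$ be the thick two-sided ideal generated by the kernels $P*P'^\vee$, where $P,P'$ are kernels on $I_m\backslash\Gr_m$. Let $J_\lambda$ be the Wakimoto sheaves. Thus $J_\lambda*J_{\lambda'}=J_{\lambda+\lambda'}$, and for dominant $\lambda$ we have $J_\lambda=\nabla_{t_\lambda}$ and $J_{-\lambda}=\Delta_{t_{-\lambda}}$.

\begin{lem}\label{approx}
There are maps $\delta=\cK_0\to\cK_1\to\cdots$ in $\cH_m$ with cones in $\cH_m^\Sat$, such that $\cK_n$ lies in the subcategory generated by the $\Delta_w$ with $w$ in the non-extended affine Weyl group and $\ell(w)\ge2n$.
\end{lem}

\begin{proof}
By \cite[Theorem 1]{B}, $\cH_m$ is the category of equivariant coherent complexes on $\widetilde{\cN}\times_{\mathfrak{gl}_m}\widetilde{\cN}$, where $\widetilde{\cN}$ is the Springer resolution. The sheaf $J_\lambda$ corresponds to $\cO(\lambda)$ on the diagonal. By \cite[Theorem 55]{B}, a complex supported over $0\in\mathfrak{gl}_m$ has all its perverse constituents in the lowest two-sided cell. These constituents are summands of objects $Q*\IC_{w_0}*Q'$, so the complex lies in $\cH_m^\Sat$. (The paper \cite{B} uses $\ell$-adic sheaves. We need only finitely many objects of geometric origin, and the usual comparison theorems apply.)

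Take the Koszul complex of the zero section of $\widetilde{\cN}$, twisted so that it reads
\[
\cO\to\Omega^1\to\Omega^2\to\cdots,
\]
where the forms are pulled back from the flag variety. Push it to the diagonal. This gives an object $S\in\cH_m^\Sat$ and a map $S\to\delta$. Its cone $\cK$ is an extension of shifts of sheaves $J_\lambda$, with $\lambda$ a nonempty sum of negative roots.

Put $\cK_n=\cK^{*n}$, with the transition maps induced by $\delta\to\cK$. Their cones lie in $\cH_m^\Sat$. The object $\cK_n$ is an extension of shifts of sheaves $J_\lambda$ with $\lambda$ in the root lattice and $\langle2\rho,\lambda\rangle\le-2n$.

For such a $\lambda$, choose a dominant $\eta$ with $\eta-\lambda$ dominant. Then
\[
\RHom(J_\lambda,\nabla_w)=\RHom(\Delta_{t_{\lambda-\eta}},\Delta_{t_{-\eta}}*\nabla_w).
\]
The first argument on the right is the standard sheaf of a cell of dimension $\langle2\rho,\eta-\lambda\rangle$. The second is supported on cells of dimension at most $\langle2\rho,\eta\rangle+\ell(w)$. So this complex vanishes if $\ell(w)<2n$. Thus $J_\lambda$ has zero stalks at all such $w$, and its standard filtration gives the claim.
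\end{proof}

\subsection{Full faithfulness}\label{ff}

\begin{prop}\label{faithful}
$\Phi$ is fully faithful.
\end{prop}

\begin{proof}
Let $F,F'\in\cC^\gr$. We must show that there are no maps from $\Cone(\iota\Phi F\to F)$ to shifts of $F'$. Let $X\in\Ind\cC$ be the image of this cone after forgetting the grading. Each graded Hom complex in question is a direct summand of $\RHom(X,F')$, up to a shift. So it suffices to show that $\RHom(X,F')=0$.

By construction, $X$ is right orthogonal to $\cC^\Sat$. Let $S\in\cH_M^\Sat\boxtimes\cH_N^\Sat$. Then $S^\vee*\cC\subset\cC^\Sat$, so by adjunction $S*X$ is right orthogonal to $\cC$. Hence
\begin{equation}\label{kill}
S*X=0 .
\end{equation}

For each factor $\GL_m$, put $\cK_\infty=\colim\cK_n$, and let $S_m\in\Ind\cH_m^\Sat$ be the fibre of $\delta\to\cK_\infty$. For $X'\in\cC$, Lemmas \ref{support} and \ref{approx} give $\RHom(\cK_n*X',F')=0$ for large $n$. Therefore $\RHom(\cK_\infty*X',F')=0$. Passing to colimits, this holds for every $X'\in\Ind\cC$. So
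\[
\RHom(X',F')=\RHom(S_m*X',F')\qquad\text{for all }X'\in\Ind\cC .
\]
Apply this once for each factor. We get $\RHom(X,F')=\RHom(S_M*S_N*X,F')$, which vanishes by \eqref{kill}.
\end{proof}

\subsection{Essential surjectivity}\label{surj}
For $w\in W$ put $\Omega_w=\Phi(\nabla_w*E)$. These objects are nonzero by Proposition \ref{faithful}.

\begin{prop}\label{bundle}
For some $w\in S_M$, the object $\Omega_w$ is a vector bundle on $Z_\sigma$ with $\sigma$ increasing.
\end{prop}

\begin{proof}
Let $w\in W$, let $\lambda$ be regular dominant, and put $X_V=r^*(\IC_V*E^\sph)$. We have $\ell(t_\lambda)=\ell(w)+\ell(w^{-1}t_\lambda)$, so $\nabla_{t_\lambda}=\nabla_w*\nabla_{w^{-1}t_\lambda}$. Full faithfulness and the Hecke compatibility give
\begin{align*}
\RHom^\gr(V\otimes\cO(-\lambda),\Omega_w)&=\RHom^\gr(\Delta_{w^{-1}}*\Delta_{t_{-\lambda}}*X_V,\,E),\\
\RHom^\gr(\Omega_w,V\otimes\cO(\lambda))&=\RHom^\gr(\Delta_{t_{-\lambda}w}*E,\,X_V).
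\end{align*}
In the second line, move $r^*$ and $\IC_V$ to the left by adjunction. Then both complexes lie in $D^{\le0}$ by Lemma \ref{ineq}. Let $V$ vary and take $\lambda$ sufficiently ample. Serre's theorem gives
\begin{equation}\label{amp}
\Omega_w\in D^{\le0},\qquad\RcHom(\Omega_w,\cO_\St)\in D^{\le0}\qquad\text{for all }w\in W.
\end{equation}

Let $w'$ be the longest element of the subgroup of $S_N$ generated by $s_{M+1},\dots,s_{N-1}$. Its length is $\epsilon$. By Lemma \ref{cl} c), each of these reflections satisfies $\Theta_s\Phi(E)=0$, and so $T_s\Phi(E)=\Phi(E)[1]$. Hence $\Omega_{ww'}=\Omega_w[\epsilon]$ for $w\in S_M$. Applying \eqref{amp} to $ww'$ gives
\[
\RcHom(\Omega_w,\cO_\St)\in D^{\le-\epsilon}\qquad\text{for all }w\in S_M .
\]

By Lemma \ref{cl} b), the ring $R$ acts on $E$ through its quotient $H^\bullet_{I_M}(\pt)$. So $\Phi(E)$ is supported over an $M$-dimensional linear subspace $\Gamma\subset\ct$. Proposition \ref{cm} shows that $\Gamma=\Gamma_{\sigma_0}$ for some $\sigma_0$.

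The two actions of $R$ on $\nabla_w$ differ by $w$. So for $w\in S_M$, the object $\Omega_w$ is supported over $w\Gamma=\Gamma_{\sigma_0\circ w^{-1}}$. Choose $w$ such that $\sigma=\sigma_0\circ w^{-1}$ is increasing, and apply Proposition \ref{cm} again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\cC'\subset\cC^\gr$ be the smallest thick subcategory that contains $E$ and is stable under grading shifts and under all $\Delta_w$, $\nabla_w$ and $B_s$. By Proposition \ref{faithful}, $\Phi(\cC')$ is a thick subcategory of $\Coh^\gr(\St)$. It is stable under the $\Theta_s$ and the $T_w^{\pm1}$, hence under twists by line bundles. By Proposition \ref{bundle}, it contains a nonzero vector bundle on some $Z_\sigma$ with $\sigma$ increasing. So $\Phi(\cC')=\Coh^\gr(\St)$ by Proposition \ref{gen}.

Since $\Phi$ is fully faithful on all of $\cC^\gr$, it is an equivalence and $\cC'=\cC^\gr$. Shearing gives $\cC\simeq\Coh^{\cG}(\St^\bullet)$ and part c). Parts a) and b) follow from Proposition \ref{sat} and the construction of $\Phi$.
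\end{proof}

\end{document}
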